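\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\p}{\mathbb{P}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\kk}{\Bbbk}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Interpolation along multiple linear spaces]{An Alexander--Hirschowitz theorem for multiple linear spaces in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Alexander--Hirschowitz Theorem computes the dimension of the system of hypersurfaces of degree $d$ in $\p^r$ singular at general points. We compute it for hypersurfaces with arbitrary multiplicities less than $d$ along any number of general linear spaces, provided that $r+1\ge C(d)(\dim\Pi+1)$ for each of these spaces $\Pi$. The ground field has any characteristic, and the linear form of the hypothesis is optimal. In this range a nonempty system is special exactly when two of the multiplicities add up to at least $d+2$.
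\end{abstract}

\maketitle

\section*{Introduction}

We work over an algebraically closed field $\kk$. Let $\Pi_1,\dots,\Pi_n\subset\p^r$ be general linear spaces, with $\dim\Pi_i=s_i-1$, and let
$$\LL=\LL_{r,d}(m_1\Pi_1,\dots,m_n\Pi_n)$$
be the system of hypersurfaces of degree $d$ with multiplicity at least $m_i$ along $\Pi_i$. Counting the conditions given by each $m_i\Pi_i$ separately, one gets the \emph{virtual dimension}
$$v(\LL)=\binom{r+d}{r}-1-\sum_{i}\sum_{j<m_i}\binom{r-s_i+j}{j}\binom{s_i+d-j-1}{d-j}.$$
The system is \emph{special} if its dimension exceeds $\max\{v(\LL),-1\}$. For double points the special systems are classified in \cite{AH1}; other proofs are in \cite{BO,Po}.

\begin{thm}[Alexander--Hirschowitz]\label{AH}
For $n$ general double points and $d\ge2$, the system $\LL$ is special only if $d=2$ and $2\le n\le r$, or if $(r,d,n)$ is one of $(2,4,5)$, $(3,4,9)$, $(4,4,14)$, $(4,3,7)$.
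\end{thm}

Our result allows all multiplicities below $d$, supports of dimension up to a fixed fraction of $r$, and all characteristics. Put $k_i=d+1-m_i$ and
$$\kappa_i(t)=(1-t)^{s_i}\sum_{j<k_i}\binom{s_i+j-1}{j}t^j,\qquad
\sum_{j}\chi_jt^j=\frac{\prod_i\kappa_i(t)}{(1-t)^{r+1}}.$$

\begin{thm}\label{main}
For every $d\ge2$ there is a constant $C(d)$, independent of $\kk$ and $n$, such that the following holds. If $1\le m_i\le d-1$ and $r+1\ge C(d)s_i$ for all $i$, then
$$\dim\LL=\begin{cases}\chi_d-1&\text{if }\chi_1,\dots,\chi_d>0,\\-1&\text{otherwise.}\end{cases}$$
\end{thm}

\begin{cor}\label{cor}
Under these hypotheses, $\LL$ is special if and only if it is nonempty and $m_i+m_j\ge d+2$ for some $i\ne j$. In particular, general double linear spaces give a non-special system for every $d\ge3$.
\end{cor}

For reduced lines, non-speciality is a theorem of Hartshorne and Hirschowitz \cite{HH}. Carlini, Catalisano and Geramita conjectured it for all general unions of disjoint reduced linear spaces. They treated the case of lines and one plane \cite{CCG1} and the case of quadrics \cite{CCG2}. Corollary \ref{cor} proves their conjecture whenever $s_i\le(r+1)/C(d)$ for all $i$.

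For points of bounded multiplicity in a fixed $\p^r$, non-speciality in large degree was proved in \cite{AH2}. In low degree the linear spans of the points give obstructions, studied in \cite{Ch,BDP}. For points one has $\kappa_i=1-t^{k_i}$, and our formula becomes the one predicted by Fr\"oberg and Iarrobino \cite{Fr,Ia}. That prediction is false without a restriction on the degree, by work of Boij and Lundqvist \cite{BL}. Its analogue for general forms of degree $k$ in many variables was proved up to degree $2k-1$ by Boij, Dannetun and Lundqvist \cite{BDL}. What we stress in Theorem \ref{main} is its uniformity in the characteristic and in the dimension of the supports. It applies, for instance, to a bounded number of spaces whose dimension is proportional to $r$. We do not compute $C(d)$, so we do not recover Theorem \ref{AH} for small $r$.

In Section \ref{specials} we describe the obstructions and compare forms with tensors. Section \ref{tensors} treats the problem for tensors. It starts from the slicing argument by which He, Li, Sun and Zhang \cite{HLSZ} proved that Shearer's bound \cite{Sh} is tight in the quantum local lemma. In Section \ref{first} we specialize the $\Pi_i$ until the surviving forms are exactly the multilinear forms in $d$ small groups of variables. In Section \ref{second} we move some of the $\Pi_i$, so that the redundant conditions remove these forms. Recovering redundant conditions by a deformation is in the spirit of the differential Horace method \cite{AH2}. Reserving a small structure to take up an unknown remainder is modelled on the absorbing method of \cite{RRS}.

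\section{The special cases}\label{specials}

Put $N=r+1$, $\p^r=\p(V)$ and $\Pi_i=\p(E_i)$. We call $E_i$ a \emph{flat} and $k_i\in[2,d]$ its \emph{exponent}. In this section any $d$ of the flats are assumed independent, and $E_I=\sum_{i\in I}E_i$.

Let $F$ be a homogeneous polynomial representation of $GL(V)$ of degree at most $d$. For $|I|\le d$ choose a complement of $E_I$, and let $J_I(F)$ be the part of $F$ of degree at least $k_i$ in $E_i$ for all $i\in I$. It does not depend on the complement. Put $J_I(F)=0$ for $|I|>d$. The inclusions, with alternating signs, define a complex with terms $\bigoplus_{|I|=p}J_I(F)$, whose homology we denote by $H_p(F)$. The complex is an exact functor of $F$. Its cycles of degree one are the \emph{relations}, and its boundaries of degree one are the \emph{trivial} relations.

The divided power $\Gamma^dV\subset V^{\otimes d}$ is dual to the space of forms of degree $d$, and $J_i(\Gamma^dV)$ is the annihilator of the forms with multiplicity $m_i$ along $\Pi_i$. Moreover $\dim J_I(\Gamma^dV)$ is the coefficient of $t^d$ in $(1-t)^{-N}\prod_{i\in I}(1-\kappa_i)$. Hence
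\begin{equation}\label{euler}
\dim\LL+1=\dim H_0(\Gamma^dV),\qquad \chi_d=\sum_p(-1)^p\dim H_p(\Gamma^dV).
\end{equation}
If $m_i+m_j\ge d+2$, then $J_{ij}(\Gamma^dV)\ne0$ and the conditions are dependent. If there is no such pair, then $\chi_d=v(\LL)+1$. Thus Corollary \ref{cor} follows from Theorem \ref{main}.

The hypothesis of the theorem cannot be sublinear in the $s_i$, since the formula fails for two reduced proper subspaces that meet. Also, $C(d)>2d-1$ for $d\ge3$. Indeed, $2d+1$ general points of $\p^{2d-2}$ lie on a rational normal curve, along which the $d\times d$ Hankel determinant has multiplicity $d-1$, whereas $\chi_d=\binom{2d+1}{d-1}\frac{6-2d}{d(d+3)}\le0$.

\subsection{From forms to tensors}
The next lemma replaces averaging over the symmetric group, which is not available in small characteristic. In $V/E_I$ we use the images of the flats $E_i$ with $i\notin I$.

\begin{lemma}\label{char}
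Suppose that $H_1((V/E_I)^{\otimes j})=0$ whenever $j<d$ and $|I|\le d-j$. Let $B$ be a tensor product of divided powers of $V$, of total degree $d$. Then $H_p(B)=0$ for $p\ge2$, and $H_1(B)\to H_1(V^{\otimes d})$ is injective.
\end{lemma}

\begin{proof}
By induction on $d$, for $j$ and $I$ as in the statement, all products of divided powers of $V/E_I$ of degree $j$ have $H_p=0$ for $p\ge1$. We claim that
\begin{equation}\label{van}
H_p(F\otimes B')=0\quad\text{for }p>q,
\end{equation}
if $F$ is any representation of degree $q\ge1$ and $B'$ is a product of divided powers of degree $d-q$. With subscripts denoting lower bounds on the degrees in the $E_i$, $i\in I$, we have
$$J_I(F\otimes B')=\sum_{0\le b_i\le k_i}F_{\ge(k_i-b_i)}\otimes B'_{\ge(b_i)}.$$
Filter the complex by upper bounds on $\sum_{i\in I}(k_i-b_i)$. The graded differential removes only indices with $b_i=k_i$. So the graded complex splits according to the set $I_1=\{i:b_i<k_i\}$ and the numbers $b_i$, $i\in I_1$. Each summand is a sum of complexes of products of divided powers of $V/E_{I_1}$, of degree at most $d-q$, shifted by $|I_1|$. It vanishes unless $|I_1|\le q$. This proves (\ref{van}).

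Taking $F=V$ gives $H_p(V\otimes B')=0$ for $p\ge2$. From the inclusion $\bigwedge^qV\subset V^{\otimes q}$, and (\ref{van}) for its cokernel, we then get $H_p(\bigwedge^qV\otimes B')=0$ for $p\ge q\ge2$. Now tensor with $B'$ the dual Koszul complex
$$0\to\Gamma^qV\to V\otimes\Gamma^{q-1}V\to{\textstyle\bigwedge^2}V\otimes\Gamma^{q-2}V\to\dots\to{\textstyle\bigwedge^q}V\to0,$$
which is exact in every characteristic. It follows that $H_p(\Gamma^qV\otimes B')$ injects into $H_p(V\otimes\Gamma^{q-1}V\otimes B')$ for $p\ge1$. By iteration $H_p(B)$ injects into $H_p(V^{\otimes d})$, which is zero for $p\ge2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}, part I}
Let $w_i=\dim\Gamma^{k_i}E_i$ be the \emph{weight} of $E_i$. Consider a sequence of interpolation problems with $d$ fixed and $\max s_i/N\to0$; the field may vary. Suppose that the limits
$$p_h=\lim\frac{h!}{N^h}\sum_{k_i=h}w_i\qquad(2\le h\le d)$$
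exist. We have $\kappa_i(t/N)=1-w_iN^{-k_i}(t^{k_i}+o(1))$ up to degree $d$, and $w_iN^{-k_i}\to0$, both uniformly in $i$. Therefore $j!\chi_j/N^j\to a_j$, where
\begin{equation}\label{aj}
\sum_j a_j\frac{t^j}{j!}=\exp\Big(t-\sum_hp_h\frac{t^h}{h!}\Big),\qquad
a_{j+1}=a_j-\sum_h\binom{j}{h-1}p_ha_{j+1-h}.
\end{equation}
We call the sequence \emph{critical} if $\chi_d\le0$ for all its terms, $a_d=0$, and $a_j>0$ for $j<d$.

\begin{prop}\label{critical}
A critical sequence has a term for which $H_p(\Gamma^dV)=0$ for all $p\neq1$.
\end{prop}

This implies the theorem. Otherwise there is a sequence of counterexamples with $\max s_i/N\to0$. In a term with $\chi_1,\dots,\chi_d>0$, add simple points until $\chi_d=0$. In any other term, keep the shortest initial list of flats for which some $\chi_j$, $j\le d$, is at most $0$. In both cases $\chi_1,\dots,\chi_d$ become positive when the last flat is removed.

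The number $\chi_h+\sum_{k_i=h}w_i$ depends only on $N$ and the flats of exponent less than $h$. So induction on $h$ gives $\sum_{k_i=h}w_i=O(N^h)$. On a subsequence the $p_h$ exist, $a_1,\dots,a_d\ge0$, and $\chi_j\le0$ for a fixed $j$, whence $a_j=0$. By (\ref{aj}), the first vanishing $a_j$ is followed by a negative one. Thus $j=d$ and the subsequence is critical.

Apply Proposition \ref{critical}. If we shortened the list, then $\LL$ is empty. If we added points, then also $H_1=0$ by (\ref{euler}). A simple point occurs in no trivial relation, so the added points impose independent conditions on $\LL$, and they make it empty. In both cases $\LL$ has the asserted dimension, a contradiction.

From now on we fix a critical sequence, and an exponent $k$ with $p_k>0$. Constants implied by $O(\cdot)$ depend only on $d$ and the $p_h$.

\section{Tensor systems}\label{tensors}

A \emph{tensor system} consists of vector spaces $V_x$, indexed by a set $S$ of at most $d$ \emph{sites}, and of \emph{members} $i$, each with an exponent $k_i\le d$ and subspaces $E_{i,x}\subset V_x$, possibly zero. For $e\subset S$ write $V_e=\bigotimes_{x\in e}V_x$ and $E_{i,e}=\bigotimes_{x\in e}E_{i,x}$. Put
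$$J_i=\sum_{|e|=k_i}E_{i,e}\otimes V_{S-e},\qquad
J_{ij}=\sum_{\substack{|e|=k_i,\ |e'|=k_j\\e\cap e'=\emptyset}}E_{i,e}\otimes E_{j,e'}\otimes V_{S-e-e'}.$$
Relations and trivial relations refer to the complex $\bigoplus J_{ij}\to\bigoplus J_i\to V_S$. A member may have a \emph{port}, that is, a linear map $\pi_i$ on $J_i$ which kills all the $J_{ij}$; otherwise we set $\pi_i=0$. The \emph{span} of the system is $\sum\ker\pi_i$. The system is \emph{exact} if every relation $(g_i)$ with all $\pi_i(g_i)=0$ is trivial. When we restrict a system to a proper subset of the sites, we forget the ports.

Exactness is an open condition as the $E_{i,x}$ move in their Grassmannians. If the ports have constant rank, the dimension of the span is lower semicontinuous. So we may argue by specialization. If a specialization makes the system a direct sum, we may specialize further in a different way for each summand, because all our parameter spaces are irreducible.

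A member is a \emph{box of type} $e$ if $|e|=k_i$ and $E_{i,x}=0$ for $x\notin e$. Its \emph{volume} is $\dim E_{i,e}$. In a system of boxes, the \emph{density} $p_e$ is the total volume of type $e$ divided by $\dim V_e$. Define $q(\emptyset)=1$ and
\begin{equation}\label{rec}
q(T)=q(T-x)-\sum_{x\in e\subset T}p_e\,q(T-e)\qquad(x\in T\subset S).
\end{equation}
Equivalently, $q(T)$ is the sum of $\prod(-p_e)$ over all families of disjoint types in $T$. If $p_e=p_{|e|}$ for all $e$, with $p_1=0$, then $q(T)=a_{|T|}$.

\subsection{Some useful lemmas}

\begin{lemma}\label{basic}
{\rm(a)} Suppose $V_x=V'_x\oplus V''_x$, and that each member lies entirely in the $V'_x$ or entirely in the $V''_x$. The summand $V'_T\otimes V''_{S-T}$ is exact if, without ports, the first family is exact on $T$ and the second on $S-T$.

{\rm(b)} A system of boxes which is exact on $S$ and on all its subsets remains so if boxes are shrunk or removed.
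\end{lemma}

\begin{proof}
Part (a) is the K\"unneth formula. For (b), replace one box $W=W'\oplus W''$ of type $e$ by $W'$, and write a relation of the new system as a trivial relation of the old one. The terms involving $W''$ form an element of $W''\otimes\{\text{relations on }S-e\}$. They are therefore a trivial relation among the other boxes.
\end{proof}

Consider boxes of volume one. To \emph{slice} a site $x$ is to choose a basis of $V_x$ and to specialize every nonzero $E_{i,x}$ to a coordinate line. The system becomes a direct sum of slices, one for each basis vector. We always put boxes of only one type $e\ni x$ in a slice.

If $e=\{x\}$, the slice receives one box; it is then exact and spanned by that box. Otherwise the slice is a system on $S-x$ in which $p_{e-x}$ has increased by some amount $z$. Its trivial relations are trivial in the original system, since the new boxes all have the same type. Its function $q_z$ satisfies $q_z(S-x)=q(S-x)-zq(S-e)$. If $q>0$ on all subsets of $S-x$, then
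\begin{equation}\label{pos}
q_z>0\text{ on all subsets of }S-x\quad\text{for }0\le z<z_e:=\frac{q(S-x)}{q(S-e)}.
\end{equation}
Indeed, at the first $z$ for which some $q_z(T)$ vanishes, $q_z$ is nonnegative. It is then decreasing in $T$ by (\ref{rec}), so $q_z(S-x)=0$.

The next lemma and its proof are a version for decomposable tensors of the argument in \cite{HLSZ}.

\begin{lemma}\label{shearer}
Fix rational densities with $q(T)>0$ for all $T\subset S$. If the $\dim V_x$ are sufficiently divisible, general boxes of volume one form an exact system, whose span has codimension $q(S)\dim V_S$.

The same holds if each $E_{i,x}$ is only general in some subspace containing a fixed $V'_x\subset V_x$, provided that the rational numbers $1-\dim V'_x/\dim V_x$ are small in terms of $d$ and $\min q$.
\end{lemma}

\begin{proof}
Since $q(S)>0$, we have $\sum_{e\ni x}p_e/z_e<1$, where $z_{\{x\}}=1$. Give a proportion $p_{\{x\}}$ of the slices to the type $\{x\}$, and a rational proportion slightly greater than $p_e/z_e$ to each other type $e\ni x$. Distribute the boxes evenly, and conclude by (\ref{pos}), induction on $|S|$ and (\ref{rec}). For the second assertion, specialize into the $V'_x$. This changes the densities only slightly, so Lemma \ref{basic}(a) and the first assertion apply. The codimensions in the summands add up to $q(S)\dim V_S$, and ranks are locally constant where the complex is exact.
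\end{proof}

\subsection{Systems with a corner}
Let $|S|=d$ and $V_x=U_{x,0}\oplus\dots\oplus U_{x,d}$, with $\dim V_x=D$ and $\dim U_{x,\lambda}=\theta_\lambda D>0$ for $\lambda\ge1$. We call $\lambda\ge1$ a \emph{label}, and $U_{x,0}$ \emph{unlabelled}. The summands of $V_S$ are indexed by words in $0,\dots,d$. The \emph{corner} is the sum of those indexed by permutations of $[d]=\{1,\dots,d\}$. Take general boxes of volume one in the following classes.
\begin{itemize}
\item For $2\le h\le d$ and $L\subset[d]$ with $|L|=h-1$: \emph{ordinary} boxes with factors in $U_{x,0}\oplus\bigoplus_{\lambda\in L}U_{x,\lambda}$, of density $\rho_h/\binom d{h-1}$ on every $h$-set.
\item Boxes with unlabelled factors, of density $\mu_0$ on every $k$-set.
\item For $\Lambda\subset[d]$ with $|\Lambda|=k$: boxes with unlabelled factors, of density $\mu_\Lambda$ on every $k$-set $e$. These have a port, namely the projection to the words which on $S-e$ are permutations of $[d]-\Lambda$.
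\end{itemize}
No $J_i$ has a component in the corner. The \emph{excess} of this system, or of a summand of one of its specializations, is
$$\delta=q(S)+\Big(\sum_i\operatorname{rank}\pi_i-\dim(\text{corner})\Big)\Big/\dim V_S.$$

\begin{prop}\label{corner}
There is $\eta>0$ with the following property. Let the $\theta_\lambda,\mu_0,\mu_\Lambda,\rho_h$ be rational, with $\theta_\lambda,\mu_0,\mu_\Lambda,|\rho_h-p_h|\le\eta$, and let $D$ be sufficiently divisible. Then the system is exact on every proper subset of $S$. If $\delta\ge0$, it is exact on $S$. If $\delta\le0$, its span is the sum of all the summands outside the corner.
\end{prop}

\begin{proof}
The first assertion follows from Lemma \ref{shearer}, since $a_j>0$ for $j<d$. We have $\delta=O(\eta)$, and the coefficient of $p_e$ in $\delta$, for a $k$-set $e$, is $-a_{d-k}+O(\eta)$. We change the ordinary densities on one $k$-set equally, by $O(\eta)$, so that $\delta=0$. By Lemma \ref{basic}(b) it suffices to prove both conclusions in this case. Below, $\gamma>0$ is independent of $\eta$ and may decrease a bounded number of times. All proportions are rational, and only finitely many occur.

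\emph{Step 1: one label at each site.} For each site $x$ in turn, split $V_x$ into $d+1$ parts of equal dimension. Part $0$ is unlabelled, and part $\lambda$ consists of $U_{x,\lambda}$ and unlabelled vectors. Specialize the factors at $x$ of the non-ordinary boxes into part $0$, and distribute each ordinary class evenly. The excesses of the summands are $O(\eta)$ and have mean zero. We make them all zero by moving between the parts a density $O(\eta)$ of ordinary boxes of one type $e\ni x$, $|e|=k$, equally from each class.

In each resulting system $V_x=V'_x\oplus U_x$, where $V'_x$ is unlabelled and $U_x$ is zero or has a single label. Call a box \emph{free} at $x$ if its factor there is general in $V_x$; otherwise that factor is general in $V'_x$. For a suitable $k$-set $e_0$ we have the following.
\begin{enumerate}
\item[(i)] $\delta=0$ and $\dim U_x=O(\eta)\dim V_x$. Also $p_e\ge\gamma$ for all $k$-sets $e$, and $q(T)\ge\gamma$ for $T\subsetneq S$.
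\item[(ii)] For each type $e$ and each $y\in e$, a proportion at least $\gamma$ of the boxes of type $e$ are free on $e-y$.
\item[(iii)] Either (a) the corner is $\bigotimes_{x\in S}U_x$ and there are no ports; or (b) the corner is zero and, for some type $e^*$, the boxes of that type free on all of $e^*$ have density at least $\gamma$. If there are ports, then $e^*=e_0$, and they belong to boxes of type $e_0$ and of density $O(\eta)$.
\end{enumerate}
Indeed, (ii) holds because some $L$ contains the labels on $e-y$. If the labels of the sites form a permutation, we are in case (a) and $e_0$ is arbitrary. Otherwise let $e^*=e_0$ be a $k$-set carrying at most $k-1$ distinct labels. Nonzero ports occur only if exactly $k$ sites are of part $0$, and then we take these sites as $e_0$.

\emph{Step 2: slicing a site $x\notin e_0$.} We show that this can be done so that every slice satisfies (i)--(iii) or is spanned by a single box. Use a basis adapted to $V'_x\oplus U_x$. Before receiving boxes, an unlabelled slice has excess $q(S-x)$, and a labelled one has excess $c=q(S-x)+O(\eta)$.

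First we fill the labelled slices. In case (b) with $x\in e^*$, use boxes of type $e=e^*$ that are free on $e^*$; here $c=q(S-x)$. Otherwise choose a $k$-set $e\ni x$, and use equal numbers of boxes free on $e-y$ for each $y\in e-x$. Each labelled slice receives density $c/q(S-e)=z_e+O(\eta)$, so its excess becomes zero. This consumes a density $O(\eta)$ of type $e$, so enough boxes are available and (ii) persists.

Next, give the remaining boxes of each type $e\ni x$ to unlabelled slices, with density $z_e$ in each, distributing every kind of box evenly. These slices have excess zero. Since $\delta=0$, the unlabelled slices are used up exactly.

Property (ii) passes to all slices. A labelled slice stays in its case of (iii), with $e^*-x$ in place of $e^*$. An unlabelled slice has no corner and no ports, and by (ii) it satisfies (b) with $e^*=e-x$, because $z_e\ge\gamma$.

It remains to bound $q_z(T)$ below for $\emptyset\ne T\subsetneq S-x$. Up to $O(\eta)$ we may take $z=z_e$, and then $q_z\ge0$ by (\ref{pos}). Choose a $k$-set $f\subset S-x$ which meets $T$ and contains some $y\notin T$. By (\ref{rec}),
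$$0\le q_z(T\cup f)\le q_z((T\cup f)-y)-\gamma q_z(T-f)\le q_z(T)-\gamma q_z(T-f).$$
Hence $q_z(T)\ge\gamma^{|T|}$.

\emph{Step 3: $S=e_0$.} For the boxes of type different from $S$, the value of $q$ on $S$ is $q(S)+p_S\ge\gamma-O(\eta)$. So Lemma \ref{shearer} applies to them. Let $Q$ be the quotient of the non-corner part of $V_S$ by their span. A box of type $S$ with a nonzero port has $\ker\pi_i=0$. The equation $\delta=0$ says that the number of the other boxes of type $S$ is $\dim Q$. We must show that they give a basis of $Q$.

By Rado's theorem \cite{Ra}, finitely many sets of vectors have independent representatives if any $j$ of the sets span a space of dimension at least $j$. The possible positions of any one box span a subspace containing $\bigotimes V'_x$, which has relative codimension $O(\eta)$. So a subfamily violating Rado's condition omits only a density $O(\eta)$. By (ii) it contains, for each $y$, a box free on $S-y$. Its positions therefore span all summands except possibly $\bigotimes U_x$. In case (a), they span $Q$. In case (b) with $e^*=S$, the subfamily contains a box free on $S$. In case (b) with $e^*\ne S$, the boxes of type $e^*$ project onto $\bigotimes_{x\in e^*}U_x$, so the other summands span $Q$. Thus Rado's condition holds.
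\end{proof}

\subsection{Cubes and sparse systems}\label{cubes}
A \emph{cube} is a box whose factors all have the same dimension, which is a power of two. We use the following elementary fact. Suppose that the sides of some cubes divide the sides of some larger boxes of the same type. Then the cubes can be placed in these boxes as disjoint coordinate subcubes, in decreasing order of size, until the cubes run out or the boxes are full.

Take a system of dimension $D_0$ given by Lemma \ref{shearer} or Proposition \ref{corner}, tensor each site with $\kk^{D/D_0}$, and place cubes in the enlarged boxes. Together with Lemma \ref{basic}(b) this gives the following. \emph{For general cubes whose sides divide $D/D_0$, the exactness statements hold if the density of each class and type is at most the prescribed one. The spanning statement of Proposition \ref{corner} holds if it is at least the prescribed one.}

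\begin{lemma}\label{sparse}
There is $\delta_0>0$, depending only on $d$, with the following property. Suppose that $\dim V_x\ge D$ for all $x$, that the $E_{i,x}$ are general of dimension at most $\sigma_i$, a power of two, and that $\sum_i(\sigma_i/D)^{k_i}\le\delta_0$. Then the system is exact.
\end{lemma}

\begin{proof}
Put $M=2\cdot16^d$. Choose $A$ large, and then $\delta_0$ small. We use induction on $D$. Since $\sigma_i\le\delta_0^{1/d}D$, there are no members if $D$ is small. At most $A$ members have $(\sigma_i/D)^{k_i}\ge\delta_0/A$. We give each of them its own direct summands, of total dimension less than $D/2$ at each site. By Lemma \ref{basic}(a) it suffices to treat the other members, on $S$ and likewise on its subsets.

In the rest of each $V_x$ choose $M$ independent subspaces of dimension $2D'$, where $D'=\lfloor D/4M\rfloor$. Put each $E_{i,x}$ in one of them, independently at random. The system splits into blocks. In a given block, sum $(\sigma_i/D')^{k_i}$ over the members having exactly $k_i$ nonzero subspaces, and separately over those having more. The two sums have expectations at most $16^d\delta_0$ and $\delta_0/2$, and variances at most $(8M)^{2d}\delta_0^2/A$. By Chebyshev's inequality we may assume that they are at most $(16^d+1)\delta_0$ and $\delta_0$ in every block.

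Separate these two families into complementary subspaces of dimension $D'$. The second is exact by induction. The first consists of boxes contained in cubes of small density and small relative side. It is exact by Lemma \ref{shearer} for cubes, after rounding $D'$ down to a multiple of $D_0\max\sigma_i$. Apply Lemma \ref{basic}(a).
\end{proof}

\section{The first degeneration}\label{first}

Let $G$ be the integer given by Lemma \ref{absorb} below for $\ell=d-1$ and $a=2$; that lemma is independent of this section. Put $H=(d-1)G+1$. Choose, in this order, a small rational $\theta>0$, a number $\eps>0$ small compared with $\theta^d$, and an integer $M$ large in terms of $\eps$. Then let $N\to\infty$ along the critical sequence. Since $\max s_i=o(N)$, we can choose $D$ with $MD/N\to1-3\eps$, so that $D/\sigma$ is eventually divisible by any given integer, where $\sigma$ is the largest power of two not exceeding $\max s_i$.

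Write $V=\bigoplus_{c=1}^{2M+1}V_c$, and call $c$ a \emph{colour}. For $c\le M$ let $V_c=\bar V_c\oplus Z_c$ with $\dim\bar V_c=D$. For $c>M$ let $V_c=Z_c$. Take $\dim Z_c=\lfloor\eps D\rfloor$ for $c\le2M$, so that $\dim Z_{2M+1}\ge\eps N$. The $Z_c$ are unlabelled. Each $\bar V_c$ is divided into labels as in Proposition \ref{corner}, with $\theta_1=H\theta$ and $\theta_\lambda=\theta$ for $\lambda\ge2$. Summing over the colours gives $V=U_0\oplus\dots\oplus U_d$. With $u=\theta MD$ we have $\dim U_1=Hu$ and $\dim U_\lambda=u$ for $\lambda\ge2$. Fix a basis of variables adapted to all these decompositions, and write
$$\Gamma^dV=Y\oplus Y',\qquad Y=U_1\otimes\dots\otimes U_d,\qquad\dim Y=Hu^d,$$
where $Y'$ is spanned by the remaining monomials.

Let $\sigma_i$ be the largest power of two not exceeding $\max\{1,\eps s_i\}$. Put
$$\tau_i=\lceil s_i/\sigma_i\rceil,\qquad b_i^+=\tau_i+k_i-1,\qquad
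b_i^-=\begin{cases}b_i^+&\text{if }\sigma_i=1,\\ \lfloor s_i/\sigma_i\rfloor&\text{if }\sigma_i>1.\end{cases}$$
Then $b_i^\pm=O(1/\eps)$ and
\begin{equation}\label{volume}
\binom{b_i^\pm}{k_i}\sigma_i^{k_i}=(1+O(\eps))\,w_i.
\end{equation}
Moreover, $b_i^-$ general maps $E_i\to\kk^{\sigma_i}$ induce a surjection
\begin{equation}\label{onto}
\Gamma^{k_i}E_i\longrightarrow\bigoplus_{e\subset[b_i^-],\ |e|=k_i}(\kk^{\sigma_i})^{\otimes e}.
\end{equation}
If $\sigma_i>1$, this holds because the maps are jointly surjective. If $\sigma_i=1$, it says that the products of $k_i$ out of $s_i+k_i-1$ general linear forms are independent. To see this, evaluate at the common zeros of $s_i-1$ of the forms.

\subsection{The construction}
For $2\le j\le d$ choose a $k$-set of labels $\Lambda_j$ containing $1$ and $j$. Take $2G$ \emph{strip frames} for each $j$. These are boxes with sides indexed by $\Lambda_j$, of length $u/2$ for the label $j$ and $u$ for the others. Take also one \emph{input frame}, with sides indexed by $\Lambda_2$, of length $2u$ for the label $1$ and $u$ for the others.

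To a flat of exponent $k$ associate a cube of side $\beta_i\sigma_i$, where $\beta_i$ is the largest power of two not exceeding $b_i^-/k$. Its volume is comparable to $w_i$, within factors depending only on $d$. Since $p_k>0$, we can tile all the frames with some of these cubes. The flats used are called \emph{marked}. Their total weight is $O(\theta^kN^k)$, and each inherits the set $\Lambda$ of its frame. The other flats are \emph{ordinary}. We assign to those of exponent $h$ sets $L$ of $h-1$ labels, so that the weights of the classes agree up to $o(N^h)$.

Let $\mathscr F$ be the irreducible family of embeddings $E_i\to V$ in which a marked flat lies in $U_0$, and an ordinary flat lies in $U_0\oplus\bigoplus_{\lambda\in L}U_\lambda$. Throughout $\mathscr F$ we have $J_i(\Gamma^dV)\subset Y'$.

For a marked flat fix general maps $\xi_{i,\lambda}:E_i\to\kk^{\beta_i\sigma_i}$, for $\lambda\in\Lambda$, and put $X_\Lambda=\bigotimes_{\lambda\in[d]-\Lambda}U_\lambda$. Its port is the composition
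$$\pi_i:J_i(\Gamma^dV)\to\Gamma^kE_i\otimes X_\Lambda\to(\kk^{\beta_i\sigma_i})^{\otimes\Lambda}\otimes X_\Lambda$$
of the projection given by the labels with $\bigotimes\xi_{i,\lambda}$. It is surjective by (\ref{onto}). On $J_i(V^{\otimes d})$ we take as port the collection of the same maps for all orderings of the sites. The ports kill trivial relations, because $k_j$ factors from another flat $E_j$ cannot carry $k_j$ distinct labels. By the tilings, the sum of the targets of the $\pi_i$ is $P_{\rm str}\oplus P_{\rm in}$, a sum of one space $(\text{frame})\otimes X_\Lambda$ for each frame, and
\begin{equation}\label{dims}
\dim P_{\rm str}=\dim Y-u^d,\qquad\dim P_{\rm in}=2u^d.
\end{equation}

\begin{prop}\label{bulk}
For infinitely many terms of the sequence, the general member of $\mathscr F$ has the following properties.
\begin{enumerate}
\item[(a)] $H_p(\Gamma^dV)=0$ for $p\ge2$, and the ports embed $H_1(\Gamma^dV)$ in $P_{\rm str}\oplus P_{\rm in}$.
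\item[(b)] Every element of $Y'$ is a sum $\sum g_i$, with $g_i\in J_i(\Gamma^dV)$, such that $(g_i)$ maps to zero in $P_{\rm str}$.
\end{enumerate}
\end{prop}

We use two specializations, one for each sign $\pm$. For each flat choose at random $b_i^\pm$ \emph{primary} colours in $[1,M]$ and $d$ further colours in $[M+1,2M]$. Together they form its \emph{support}. For $c$ in the support, the component of $E_i\to V$ in $V_c$ is a general map $E_i\to\kk^{\sigma_i}$ followed by a general embedding with the permitted labels. Call the image of this embedding $E_{i,c}$. The other components are zero. For a marked flat, choose at random $k$ disjoint groups of $\beta_i$ primary colours, and let the maps to $\kk^{\sigma_i}$ in these groups be the components of the $\xi_{i,\lambda}$.

Each $k_i$-set $e$ of primary colours gives a cube $\bigotimes_{c\in e}E_{i,c}$, and we assign it a class as in Proposition \ref{corner}. For an ordinary flat the class is $(k_i,L)$. For a marked flat it is $\Lambda$ if $e$ meets all $k$ groups, and it is the unlabelled class without port otherwise. For the sign $-$ we disregard the ports of the input frame.

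There are boundedly many sets of colours, and each cube of exponent $h$ has volume $o(N^h)$. By Chebyshev's inequality we may assume that the density of each class on each set of colours is within $o(1)$ of its expectation, which does not depend on the set. By (\ref{volume}) the total density on an $h$-set is $p_h+O(\eps)$. The density of class $\Lambda$ is $k!N^{-k}$ times the volume of the relevant frames, up to $O(\eps)$. Pass to a subsequence on which all these expectations converge. The densities then have fixed rational upper and lower bounds, within $O(\eps)$ of them, to which Proposition \ref{corner} applies. By (\ref{dims}) and $a_d=0$, the excess of these bounds is
\begin{equation}\label{sign}
\delta=\pm\,d!\,\theta^d+O(\eps).
\end{equation}

\subsection{Proof of Proposition \ref{bulk}(a)}
Take the sign $+$. We first show that the tensor system on $V^{\otimes d}$, with its ports, is exact. On the first factor alone, apply a one-parameter subgroup which scales the colours so that earlier colours dominate. In the limit the system splits according to the colour $c_1$ of the first site. In the summand $c_1$, do the same on the second factor, but with $c_1$ moved to the end of the order. Continue in this way, always moving the colours already used to the end. The ports are projections to summands defined by colours and labels, so they are compatible with these operations.

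We arrive at blocks $V_{c_1}\otimes\dots\otimes V_{c_d}$. The projection of $E_i$ to any $\tau_i$ colours of its support is injective. So in a block, the subspace of $i$ at the site $x$ lies in $E_{i,c_x}$. It is zero unless $c_x$ is among the first $\tau_i$ colours of the support that differ from $c_1,\dots,c_{x-1}$. In particular, the nonzero subspaces of $i$ have distinct colours. They are therefore general and independent of one another, subject to the permitted labels.

Call a flat \emph{exceptional} in a block if more than $k_i$ colours of its support occur there. The probability of this is at most $C_\eps M^{-k_i-1}$, where $C_\eps$ does not depend on $M$. Since $\sum(\sigma_i/N)^{k_i}=O(1)$, the sum of $(\sigma_i/\lfloor\eps D\rfloor)^{k_i}$ over the exceptional flats has expectation at most $C'_\eps/M$. So we may also assume that this sum is at most $\delta_0$ in every block. Specialize the subspaces of the exceptional flats into the $Z_{c_x}$. By Lemma \ref{sparse} they form an exact system on every set of sites.

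Any other flat with $J_i\ne0$ in the block has exactly $k_i$ colours there. These lie among the first $\tau_i+k_i-1$ colours of its support, so they are primary. The flat is thus a box contained in one of its cubes, and it has the port of that cube. Specialize these boxes into the $\bar V_{c_x}$. If $c_1,\dots,c_d$ are distinct and at most $M$, the boxes form an exact system by Proposition \ref{corner}, Section \ref{cubes} and (\ref{sign}). Otherwise they involve only a proper subset of the sites, and they are exact even without ports. Lemma \ref{basic}(a) takes care of the summands involving some $Z_{c_x}$. Hence every block is exact.

The same argument on $j<d$ sites needs no ports. It also applies to $V/E_I$ for $|I|\le d$, after specializing the flats of $I$ to independent subspaces of $V_{2M+1}$. So the general member of $\mathscr F$ satisfies the hypothesis of Lemma \ref{char}, which gives the vanishing for $p\ge2$. A relation in $\Gamma^dV$ killed by the ports is trivial in $V^{\otimes d}$. By the same lemma it is trivial in $\Gamma^dV$.\qed

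\subsection{Proof of Proposition \ref{bulk}(b)}
Let $W\subset Y'$ be the space of the sums in (b). Call a monomial of degree $k$ \emph{admissible} if it carries at most $k-1$ distinct labels. Every monomial of $Y'$ has an admissible divisor. Let $\mathfrak n\subset Y'$ be spanned by the monomials with an admissible divisor that has a repeated colour or a variable in some $Z_c$.

We first specialize a few flats so that $\mathfrak n\subset W$. For each $L$, the divisors in question with labels in $L$ are indexed by boundedly many boxes of $k$-tuples of variables, of total volume $O(\eps N^k)$. A flat of class $(k,L)$ with $s_i\ge k$ can be made to contain all the variables of a cube of side at least $s_i/2k$. Then $J_i$ contains all monomials with a divisor in that cube. Boundedly many smaller flats do the same for a cube of side one, because the divided powers of the vectors of a space $A$ span every $\Gamma^jA$. So ordinary flats of total weight $O(\eps N^k)$ suffice. We apply the specialization with sign $-$ to the remaining flats; (\ref{sign}) is unaffected.

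By (\ref{onto}), the product of a cube of an ordinary flat of exponent $k$ with any monomial of degree $d-k$ now lies in $W$. Fix $L$ and a $k$-set $e\subset[1,M]$. The cubes of class $(k,L)$ on $e$ have density bounded below independently of $\theta$. The monomials with colours $e$ that carry some label have density $O(\theta)$. By tiling, general such cubes span all monomials in $\bigotimes_{c\in e}\bar V_c$ with labels in $L$, modulo the unlabelled ones.

A monomial of $Y'$ not in $\mathfrak n$ is squarefree. So, modulo $W$, we may replace any admissible divisor of it by a combination of unlabelled monomials with the same colours. Suppose that it has a repeated colour $c$. One replacement produces an unlabelled variable. A second replacement, with a divisor containing that variable and a variable of colour $c$, leads into $\mathfrak n$. Thus $W$ contains all monomials of $Y'$ with a repeated colour or a variable in some $Z_c$.

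Modulo these monomials, $Y'$ is the sum of the non-corner parts of the spaces $\bar V_{c_1}\otimes\dots\otimes\bar V_{c_d}$, for $c_1<\dots<c_d\le M$. By (\ref{onto}), $W$ contains the span of the system of cubes in each of them. By Proposition \ref{corner}, Section \ref{cubes} and (\ref{sign}), this span is the whole non-corner part.\qed

\section{The second degeneration}\label{second}

\subsection{Two transversality lemmas}
Let $u$ be even, and consider the space $\kk^R\otimes(\kk^u)^{\otimes\ell}$. Its basis is the set of \emph{cells} $[R]\times[u]^\ell$, and a \emph{row} is the set of cells with a given coordinate in $[R]$. A \emph{strip} of direction $j$ is the tensor product of a $u$-dimensional subspace of $\kk^R$, a $(u/2)$-dimensional subspace of the $j$-th copy of $\kk^u$, and the other copies of $\kk^u$. A row is \emph{mixed} for a set of cells if it is neither contained in the set nor disjoint from it.

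\begin{lemma}\label{plane}
Let $\ell=1$, and let $a\ge1$ and $g\ge7a$ be integers. If $\Omega$ is a set of $gu^2$ cells with at most $au$ mixed rows, then the sum of $2g$ general strips projects isomorphically onto $\kk^\Omega$.
\end{lemma}

\begin{proof}
We may add rows disjoint from $\Omega$. Choose a set $Z$ of $2au$ rows, containing the mixed ones, such that exactly half of its cells lie in $\Omega$. Two strips can span $u$ full rows. So we may assume that $g=7a$, and that the rest of $\Omega$ consists of two sets $P_0,P_1$ of $3au$ full rows each. We use the same letters for the corresponding subspaces of $\kk^R$.

Let the column $x\in[u]$ have $au+\epsilon_x$ cells of $\Omega$ in $Z$. Then $|\epsilon_x|\le au$ and $\sum\epsilon_x=0$. So we can order the columns in such a way that $f_x=-\sum_{y\le x}\epsilon_y$ always lies in $[0,2au]$. Let $v_x$ be the basis of $\kk^u$, with $v_{u+1}=0$. For $\iota\in\{0,1\}$, let $B_\iota$ be spanned by the $v_x$, and $B'_\iota$ by the $v_x+v_{x+1}$, with $x\equiv\iota\pmod2$. Specialize the strips so that they span the spaces
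$$P_{1-\iota}\otimes B_\iota,\qquad(\text{graph of an injection }Z\to P_\iota)\otimes B_\iota,\qquad A_\iota\otimes B'_\iota.$$
Here $A_\iota$ is the image of a general map $(\alpha_\iota,\alpha'_\iota):\kk^{2au}\to P_\iota\oplus P_{1-\iota}$. This takes $6a+4a+4a$ strips.

Modulo the first two kinds of strips, a column $x\equiv\iota$ becomes a quotient of $P_\iota$ of dimension $2au+\epsilon_x$. The third kind then gives a square block bidiagonal matrix. Its Laplace expansion is a sum over subsets $F_x\subset[2au]$ with $|F_x|=f_x$. The factor for the column $x$ is the determinant of the vectors of $\alpha_\iota$ with index outside $F_x$ and the vectors of $\alpha'_{1-\iota}$ with index in $F_{x-1}$. Each such factor is nonzero for general maps. Multiply the $i$-th vector of both $\alpha'_0$ and $\alpha'_1$ by $t^i$. Then a single term has lowest order in $t$, namely the one with $F_x=[f_x]$ for all $x$. So the determinant is not identically zero.
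\end{proof}

\begin{lemma}\label{absorb}
For integers $\ell,a\ge1$ there is an integer $G$, independent of $u$ and $R$, with the following property. Let $\Sigma$ be a set of cells with at most $au$ mixed rows. Suppose that its complement has $(g_1+\dots+g_\ell)u^{\ell+1}$ cells, for integers $g_j\ge G$. Then $\Sigma$, together with $2g_j$ general strips of each direction $j$, spans the whole space.
\end{lemma}

\begin{proof}
We use induction on $\ell$; the case $\ell=1$ is Lemma \ref{plane}. Put $g=7(a+4\ell)$. A \emph{$j$-plane} is the set of cells obtained by fixing all the coordinates in $[u]^\ell$ except the $j$-th.

Give each cell a value which is the sum of a function of its row and a function of its $j$-th coordinate. Suppose that in every $j$-plane the $gu^2$ cells of least value outside $\Sigma$ form a well-defined set, with at most $gu/7$ mixed rows. By Lemma \ref{plane}, the span of $\Sigma$ and $2g$ general strips of direction $j$ degenerates, under the corresponding one-parameter subgroup, to the span of $\Sigma$ and these cells. The subgroup preserves the families of strips. So we may spend these $2g$ strips and enlarge $\Sigma$ accordingly. We make the following moves of this kind. There are enough strips, and enough empty rows, if $G$ is large.

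First order the rows as full, mixed, empty. Make one move in each direction, filling the lowest rows first. Each move replaces the number of cells of $\Sigma$ over $x\in[u]^\ell$ by its average along that direction plus $gu$, rounded up or down. Afterwards $\Sigma$ consists of the lowest $h(x)$ cells over each $x$, where $|h(x)-\bar h|<\ell$ and the mean $\bar h$ is an integer.

Next make a move in direction $\ell$ which fills all rows up to $\bar h+gu-\ell$, and then continues upward only in the slice $x_\ell=1$. In each $\ell$-plane the continuation has between $0$ and $2\ell u$ cells, and the mean of this number is $\ell u$. Make a second move in direction $\ell$, using only empty rows. It fills $gu-\ell(u-1)$ rows completely, and $\ell u$ further rows outside the slice $x_\ell=1$. Finally, spend the remaining strips of direction $\ell$ on whole empty rows.

Now all the slices $x_\ell=\text{constant}$ contain the same number of cells of $\Sigma$, and each has at most $2\ell u$ mixed rows. The remaining strips are direct sums of strips in these slices. Apply the inductive hypothesis, with $a=2\ell$, to every slice.
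\end{proof}

\subsection{Proof of Theorem \ref{main}, part II}
It remains to prove Proposition \ref{critical}. Take a general member of $\mathscr F$ as in Proposition \ref{bulk}. The vanishing of $H_p(\Gamma^dV)$ for $p\ge2$ passes to general flats by semicontinuity. So we only need a deformation with $H_0(\Gamma^dV)=0$.

Let $K\subset P_{\rm str}\oplus P_{\rm in}$ be the image of the relations under the ports. By Proposition \ref{bulk} and (\ref{euler}),
$$\dim K=\dim H_1(\Gamma^dV)=\dim Y-\chi_d\ge\dim Y.$$
By Proposition \ref{bulk}(b) and the surjectivity of the ports, $K$ projects onto $P_{\rm str}$. So by (\ref{dims}), $K\cap P_{\rm in}$ contains a subspace $K'$ of dimension $u^d$.

For each frame and each of its labels $\lambda$, choose a linear map $\phi_\lambda$ from the corresponding side to $U_\lambda$. Together these define a map $\psi:P_{\rm str}\oplus P_{\rm in}\to Y$. They restrict to maps $\phi_{i,\lambda}$ on the sides of the cubes that tile the frame. Move each marked flat by
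$$v\longmapsto v+t\sum_{\lambda\in\Lambda}\phi_{i,\lambda}\,\xi_{i,\lambda}(v)\qquad(v\in E_i).$$
Extend this to an automorphism of $V$ that fixes $U_1,\dots,U_d$ and a complement of $E_i$ in $U_0$, and use it to transport $J_i$.

A term of $g_i\in J_i$ has at least $k$ factors in $E_i$. It contributes to $Y$ only if it has exactly $k$, and they acquire the $k$ labels of $\Lambda$. So the $Y$-component of the moved element is exactly $t^k\psi\pi_i(g_i)$. The ordinary flats contribute nothing to $Y$. Divide the $Y$-component of the map $\bigoplus J_i\to\Gamma^dV$ by $t^k$ and set $t=0$. We obtain
$$(g_i)\longmapsto\Big(\sum\psi\pi_i(g_i),\ \sum g_i\Big)\in Y\oplus Y'.$$
The second component is onto. Hence it suffices to choose the $\phi_\lambda$ so that $\psi(K)=Y$.

Multiply the restriction of $\psi$ to $P_{\rm in}$ by a scalar tending to zero. Since $K$ projects onto $P_{\rm str}$, the limit of $\psi(K)$ contains $\psi(P_{\rm str})+\psi(K')$. For the input frame choose coordinate embeddings. Then $\psi(K')$ has dimension $u^d$ and lies in $2u$ rows of $Y=\kk^{Hu}\otimes(\kk^u)^{\otimes(d-1)}$. A one-parameter subgroup scaling the variables degenerates it to the span of a set $\Sigma$ of $u^d$ cells in these rows. The complement of $\Sigma$ has $(d-1)Gu^d$ cells, and $\psi(P_{\rm str})$ can be the sum of any $2G$ strips of each direction. Lemma \ref{absorb} therefore gives $\psi(P_{\rm str})+\psi(K')=Y$ for a general choice. This proves Proposition \ref{critical}, and with it Theorem \ref{main}.\qed

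\begin{thebibliography}{HLSZ}
\bibitem[AH1]{AH1} J. Alexander, A. Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. 4 (1995).
\bibitem[AH2]{AH2} J. Alexander, A. Hirschowitz, \emph{An asymptotic vanishing theorem for generic unions of multiple points}, Invent. Math. 140 (2000).
\bibitem[BDL]{BDL} M. Boij, E. Dannetun, S. Lundqvist, \emph{Independence of generic forms and the Fr\"oberg conjecture}, arXiv:2605.03872.
\bibitem[BL]{BL} M. Boij, S. Lundqvist, \emph{On the Hilbert series of ideals generated by powers of general linear forms}, arXiv:2608.22823.
\bibitem[BDP]{BDP} M. C. Brambilla, O. Dumitrescu, E. Postinghel, \emph{On a notion of speciality of linear systems in $\p^n$}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem[BO]{BO} M. C. Brambilla, G. Ottaviani, \emph{On the Alexander--Hirschowitz theorem}, J. Pure Appl. Algebra 212 (2008).
\bibitem[CCG1]{CCG1} E. Carlini, M. V. Catalisano, A. V. Geramita, \emph{Bipolynomial Hilbert functions}, J. Algebra 324 (2010).
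\bibitem[CCG2]{CCG2} E. Carlini, M. V. Catalisano, A. V. Geramita, \emph{Subspace arrangements, configurations of linear spaces and the quadrics containing them}, J. Algebra 362 (2012).
\bibitem[Ch]{Ch} K. Chandler, \emph{The geometric interpretation of Fr\"oberg--Iarrobino conjectures on infinitesimal neighbourhoods of points in projective space}, J. Algebra 286 (2005).
\bibitem[Fr]{Fr} R. Fr\"oberg, \emph{An inequality for Hilbert series of graded algebras}, Math. Scand. 56 (1985).
\bibitem[HH]{HH} R. Hartshorne, A. Hirschowitz, \emph{Droites en position g\'en\'erale dans l'espace projectif}, Lecture Notes in Math. 961, Springer, 1982.
\bibitem[HLSZ]{HLSZ} K. He, Q. Li, X. Sun, J. Zhang, \emph{Quantum Lov\'asz local lemma: Shearer's bound is tight}, arXiv:1804.07055.
\bibitem[Ia]{Ia} A. Iarrobino, \emph{Inverse system of a symbolic power III: thin algebras and fat points}, Compositio Math. 108 (1997).
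\bibitem[Po]{Po} E. Postinghel, \emph{A new proof of the Alexander--Hirschowitz interpolation theorem}, Ann. Mat. Pura Appl. 191 (2012).
\bibitem[Ra]{Ra} R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. Oxford 13 (1942).
\bibitem[RRS]{RRS} V. R\"odl, A. Ruci\'nski, E. Szemer\'edi, \emph{A Dirac-type theorem for 3-uniform hypergraphs}, Combin. Probab. Comput. 15 (2006).
\bibitem[Sh]{Sh} J. B. Shearer, \emph{On a problem of Spencer}, Combinatorica 5 (1985).
\end{thebibliography}

\end{document}
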